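\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\VC}{\textup{\textsc{Vertex Coloring}}}
\newcommand{\LC}{\textup{\textsc{List Coloring}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ex}{\mathbb E}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cp}{cp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\out}{out}

\title{Faster Vertex Coloring by Palette Splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \VC{} problem asks for the chromatic number of a graph on $n$ vertices. For twenty years, the best worst-case runtime for this problem has been $2^n\poly(n)$. Faster algorithms are known for restricted inputs, such as line graphs, sparse graphs, and instances with constantly many colors.

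We give a deterministic algorithm for \VC{} that runs in $2^{n-\Omega(n^{1/3}/\log^\beta n)}$ time, where $\beta$ is an absolute constant. To our knowledge, this is the first superpolynomial improvement over $2^n$ that holds for all graphs. We obtain the same bound for \LC{} with a randomized algorithm. When there are $k$ colors, we solve both problems deterministically in $2^{k+(1-\eps_k)n}\poly(n)$ time, where $\eps_k=\Omega(1/(k^2\log^\beta k))$.

Our algorithms divide the colors into two groups and handle each group separately. Because adjacent vertices have different colors, the groups can be chosen so that the resulting vertex partition cuts noticeably more than half of the edges. We show how to turn this surplus into a test that all subsets of both sides pass, but almost all vertex sets fail. Inclusion-exclusion then only needs to visit the sets that pass.
\end{abstract}

\section{Introduction}

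The \emph{chromatic number} of a graph $G$ is the least number of colors that suffice to color its vertices so that adjacent vertices get different colors. The \VC{} problem is to compute this number for a graph with $n$ vertices. In 2006, Bj\"orklund, Husfeldt, and Koivisto \cite{BHK} solved it by inclusion-exclusion in $O^*(2^n)$ time, where $O^*$ hides factors polynomial in the input size. Their algorithm also solves \LC, in which each vertex must take a color from its own list. Whether the $2^n$ bound can be improved is a central question in exact algorithms.

One line of work restricts the graph. The base of the exponent drops below two for graphs of bounded maximum degree \cite{BHKK}, for graphs of bounded average degree \cite{GKM}, and for graphs in which a constant fraction of the vertices have bounded degree \cite{Zamir21}. Akmal and Koana \cite{AK} treated line graphs. They solved \textsc{List Edge Coloring} with $m$ edges and $k$ colors in $O^*(2^{(1-6/(5k))m})$ time, so that the saving in the exponent is inverse polynomial in $k$. Their method needs the color classes to be matchings, which Pfaffians can enumerate. The present work began by asking whether an inverse polynomial saving survives without this structure.

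Another line of work restricts the number $k$ of colors. Pratt \cite{Pratt} and Zamir \cite{Zamir26} recently gave randomized $O((2-\eps_k)^n)$ time algorithms for every fixed $k$. The refutations of the Exponential Time Hypothesis (ETH) announced in October 2026 \cite{OpenAI,Claude} improve this to $2^{o(n)}$ time for fixed $k$ \cite{Kundu}. However, when $k=n^{\Omega(1)}$ the direct encoding of a coloring has $\Omega(n\log n)$ bits, and the announced satisfiability bounds then exceed $2^n$. At the other extreme, Nederlof \cite{Nederlof} obtained an exponential saving when $k$ is linear in $n$.

Thus the known improvements on $O^*(2^n)$ require
\begin{itemize}
\item a sparse or otherwise structured graph, or
\item a number of colors that is very small or very large.
\end{itemize}
This leaves the following question.

\begin{center}
\textit{Can the chromatic number of every graph be computed in $2^n/n^{\omega(1)}$ time?}
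\end{center}

\noindent We show that it can. In the next three statements, $\beta$ is an absolute constant.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that solves \VC{} in $2^{n-\Omega(n^{1/3}/\log^\beta n)}$ time.
\end{theorem}

The heart of the proof is an inverse polynomial saving in the number of colors, valid for all graphs and all lists.

\begin{theorem}\label{thm:k}
There is a deterministic algorithm that solves \LC{} with $k\ge2$ colors in total in $O^*(2^{k+(1-\eps_k)n})$ time, where $\eps_k=\Omega(1/(k^2\log^\beta k))$.
\end{theorem}

For fixed $k$, Theorem~\ref{thm:k} gives a short deterministic proof of the result of Pratt and Zamir. Its main content is the dependence on $k$, which lets $k$ grow polynomially with $n$. We know of no earlier bound with such a dependence. Using randomness, we also extend Theorem~\ref{thm:main} to arbitrary lists.

\begin{theorem}\label{thm:list}
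There is a randomized algorithm with one-sided error that solves \LC{} with high probability in $O^*(2^{n-\Omega(n^{1/3}/\log^\beta n)})$ time, for any number of colors.
\end{theorem}

These results do not give a $(2-\eps)^n$ time algorithm for \VC, and our algorithms use exponential space. The constant $\beta$ is very large, and we have not tried to reduce it. Nothing in this paper depends on the announced refutations of ETH.

\subsection{Our Techniques}

Fix a proper coloring, and divide the colors into two groups. This divides the vertices into two sides, $X$ and $V\setminus X$. By trimmed inclusion-exclusion \cite{BHKK}, each side can be handled in time proportional to the size of any family that contains all of its subsets. Zamir \cite{Zamir23} used hypergraph containers to restrict the two sides in almost regular graphs. We instead restrict them through the number of edges between them.

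It is classical that the classes of a $k$-coloring can be divided so as to cut a $1/2+\Omega(1/k)$ fraction of the edges, and a random vertex set rarely cuts this many. The difficulty is that our family must also contain the \emph{subsets} of each side. Since a color class cannot be divided, one side may have well over half of the vertices, and its subsets might then look random.

We resolve this in two steps. First, we show that some division of the colors has imbalance at most a constant multiple of its cut surplus, whatever the sizes of the classes. Second, in a subgraph of minimum degree $\Omega(\log k)$, a random set divides almost every neighborhood almost evenly. Adding a few vertices to such a set barely changes its cut, so random sets are rarely subsets of either side. We call this method \emph{palette splitting}. It saves $\Omega(n/k^2)$ in the exponent, up to logarithmic factors, once we have a large subgraph whose degrees are neither too small nor too large.

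If there is no such subgraph, we guess the colors of a few vertices, after which many vertices have low degree. We may assume that these vertices have short lists. If their colors are spread out, the lists themselves predict which side they are on. If their colors are concentrated, the cut surplus is larger, and a smaller minimum degree suffices. These two cases cover all degrees above an absolute constant. For constant degrees we combine the domination argument of \cite{BHKK} with a degree gap argument in the style of \cite{CP,GKM}.

Finally, if the coloring is spread over many more than $n^{1/3}$ colors, we find a set of about $n^{1/3}$ vertices with distinct colors and leave it out of the inclusion-exclusion sum. Without lists, we can do this by renaming colors. With lists we use a determinant, following \cite{Bjorklund10,EKW}.

\paragraph*{Organization}
Section~\ref{sec:prelim} collects notation and standard tools. Section~\ref{sec:split} develops palette splitting, and Section~\ref{sec:template} turns it into a template that applies to every graph. We prove Theorems~\ref{thm:main} and~\ref{thm:k} in Section~\ref{sec:vertex}, and Theorem~\ref{thm:list} in Section~\ref{sec:list}. Section~\ref{sec:conclusion} lists open problems, and Appendix~\ref{sec:related} covers further related work.

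\section{Preliminaries}\label{sec:prelim}

\paragraph*{General Notation}
We write $[a]=\{1,\dots,a\}$, and $\log$ has base two. The open and closed neighborhoods of a vertex $v$ are $N(v)$ and $N[v]$. We identify a set $X\subseteq V$ with the vector $x\in\{\pm1\}^V$ that has $x_v=1$ exactly when $v\in X$. Thus $Y\subseteq X$ means $y\le x$, and $-x$ is the complement of $x$.

\paragraph*{Coloring Instances}
An \emph{instance} consists of a graph $G=(V,E)$ on $n$ vertices and lists $L_v\subseteq C$. We call $C$ the \emph{palette}. A \emph{solution} is a proper coloring $\phi$ with $\phi(v)\in L_v$ for all $v$. We write $V_c$ for the set of vertices whose lists contain $c$.

A vertex whose list is longer than its degree can always be colored last, so deleting it preserves the answer. For the same reason, we may cut every list down to at most $n$ colors. We therefore assume $|L_v|\le n$ and $|C|\le n^2$.

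To \emph{guess the colors} of a set $H\subseteq V$ means to try each proper coloring of $G[H]$ from its lists, delete $H$, and remove from each remaining list the colors of the neighbors in $H$. If lists have size at most $k$, this produces at most $k^{|H|}$ \emph{residual instances}. The original instance has a solution exactly when some residual instance does.

An algorithm \emph{detects} solutions with a given property if it answers YES whenever such a solution exists, and answers NO whenever there is no solution at all.

\paragraph*{Collision Probability}
For a solution $\phi$ and a probability distribution $\mu$ on $V$, let
\[
\cp_\phi(\mu)=\sum_{c\in C}\mu(\phi^{-1}(c))^2.
\]
This is the probability that two independent samples from $\mu$ have the same color, and it is at least $1/|C|$. For nonempty $U\subseteq V$, we write $\cp_\phi(U)$ when $\mu$ is uniform on $U$. Clearly,
\begin{equation}\label{eq:cp}
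\text{if $\nu\le\alpha\mu$ pointwise, then }\cp_\phi(\nu)\le\alpha^2\cp_\phi(\mu).
\end{equation}

\paragraph*{Hashing and Splits}
We use universal hashing to keep our algorithms deterministic.

\begin{proposition}[Universal Hashing \cite{CW}]\label{prop:hash}
Given a set $S$ and a positive integer $K$, we can construct in $\poly(|S|)$ time a family $\cH(S,K)$ of maps $S\to[K]$ such that any two distinct elements collide under at most a $1/K$ fraction of the maps.
\end{proposition}

When $|S|\le K$, we take the family to be a single injection. A \emph{split} is a map $\sigma\colon C\to\{\pm1\}$. Let $\Sigma_K$ be the set of splits $s\circ h$ with $h\in\cH(C,K)$ and $s\in\{\pm1\}^K$. We can list $\Sigma_K$ in $O^*(2^{\min(K,|C|)})$ time.

\paragraph*{Concentration}
All of our bounds on the sizes of set families come from one inequality.

\begin{proposition}[Bounded Differences \cite{McDiarmid}]\label{prop:mcd}
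Suppose that flipping coordinate $v$ changes $\Phi\colon\{\pm1\}^V\to\mathbb R$ by at most $\gamma_v$. Then for uniformly random $y$ and all $\theta>0$,
\[
\Pr[\Phi(y)\le\Ex\Phi-\theta]\le\exp\Big(-2\theta^2\Big/\sum_v\gamma_v^2\Big).
\]
\end{proposition}

\paragraph*{Trimmed Inclusion-Exclusion}
The next lemma is a form of trimmed M\"obius inversion \cite{BHKK}. We include the proof for completeness.

\begin{lemma}[Coloring Two Sides]\label{lem:sides}
Let $\sigma$ be a split, and let $\cF_+$ and $\cF_-$ be families of vertex sets with polynomial time membership tests. In $O^*(1+|\cF_+|+|\cF_-|)$ time, we can detect solutions $\phi$ such that, for $x=\sigma\circ\phi$, every $y\le x$ lies in $\cF_+$ and every $y\le-x$ lies in $\cF_-$.
\end{lemma}
\begin{proof}
Let $\mathcal D$ consist of the sets all of whose subsets lie in $\cF_+$. A set $X$ is in $\mathcal D$ exactly when $X\in\cF_+$ and $X-v\in\mathcal D$ for all $v\in X$. So we can list $\mathcal D$ in order of size within the time bound.

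Let $a_c(Y)$ count the independent subsets of $Y\cap V_c$. We have $a_c(\emptyset)=1$, and for any $v\in Y$,
\begin{equation}\label{eq:rec}
a_c(Y)=a_c(Y-v)+[v\in V_c]\cdot a_c(Y\setminus N[v]).
\end{equation}
This computes $a_c$ on $\mathcal D$. Put $T_0(Y)=\prod_{\sigma(c)=1}a_c(Y)$. Writing $V=\{v_1,\dots,v_n\}$, compute
\[
T_i(X)=T_{i-1}(X)-[v_i\in X]\cdot T_{i-1}(X-v_i)
\]
for $i\in[n]$ and $X\in\mathcal D$. Then $T_n(X)=\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}T_0(Y)$. This counts the tuples of independent sets $I_c\subseteq V_c$, one for each positive color, whose union is $X$. Hence $T_n(X)>0$ exactly when $G[X]$ can be list colored with positive colors. All integers involved have $\poly(n)$ bits.

Do the same for $\cF_-$ and the negative colors. Answer YES if some $X$ is colorable in the first table and $V\setminus X$ is colorable in the second.
\end{proof}

Taking $\cF_+=\cF_-=2^V$ recovers the $O^*(2^n)$ time algorithm of \cite{BHK}, which we call the \emph{basic algorithm}.

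\section{Palette Splitting}\label{sec:split}

In this section we construct small families for Lemma~\ref{lem:sides}, first from the edges of the graph and then from its lists.

\subsection{Cuts With Small Imbalance}

In the next lemma, $M$ should be read as the weighted adjacency matrix of the color classes. The term $s^\top Ms$ is negative when $s$ cuts more than half of the weight, and $|p^\top s|$ is the imbalance of the cut. The rounding step in the proof is pipage rounding \cite{AS}.

\begin{lemma}[Surplus Outweighs Imbalance]\label{lem:cut}
Let $M$ be a symmetric $K\times K$ matrix whose entries are nonnegative and sum to one, and let $p=M\one$. Then some $s\in\{\pm1\}^K$ satisfies
\[
s^\top Ms+\tfrac14|p^\top s|\le-\tfrac1{16}\|p\|_2^2+2\tr M.
\]
\end{lemma}
\begin{proof}
Suppose first that $M$ has zero diagonal. Call $z\in[-1,1]^K$ \emph{feasible} if $p^\top z=0$, and let $-t$ be the minimum of $z^\top Mz$ over feasible $z$. For every $s\in\{\pm1\}^K$, the number $\eta=p^\top s$ lies in $[-1,1]$, and
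\begin{equation}\label{eq:center}
p^\top(s-\eta\one)=0,\qquad (s-\eta\one)^\top M(s-\eta\one)=s^\top Ms-\eta^2.
\end{equation}
In particular, $(s-\eta\one)/2$ is feasible. For uniformly random $s$ we have $\Ex\,s^\top Ms=0$ and $\Ex\,\eta^2=\|p\|_2^2$. Therefore $t\ge\|p\|_2^2/4$.

Take a minimizer $z$ with as few coordinates in $(-1,1)$ as possible. Each such coordinate $i$ has $p_i>0$, since otherwise row $i$ of $M$ is zero and we could set $z_i=1$. Suppose there are two such coordinates $i$ and $j$. The direction $u=p_je_i-p_ie_j$ satisfies $p^\top u=0$ and $u^\top Mu=-2p_ip_jM_{ij}\le0$. So the objective is concave on the feasible segment through $z$ in direction $u$. One endpoint of this segment is then a minimizer with fewer coordinates in $(-1,1)$, a contradiction.

Hence $z$ has at most one coordinate in $(-1,1)$. The objective is affine in that coordinate, so rounding it in the better direction gives $s\in\{\pm1\}^K$ with $s^\top Ms\le-t$.

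Let $\eta=p^\top s$ for this $s$. The vector $(s-\eta\one)/(1+|\eta|)$ is feasible, so \eqref{eq:center} and the definition of $t$ give
\[
t+\eta^2\le-s^\top Ms+\eta^2\le t(1+|\eta|)^2\le t+3t|\eta|.
\]
Thus $|\eta|\le3t$, and $s^\top Ms+|\eta|/4\le-t/4\le-\|p\|_2^2/16$.

For general $M$, let $q$ be its diagonal and $\delta=\tr M$. If $\delta=1$, every $s$ works. Otherwise write $M=(1-\delta)M'+\operatorname{diag}(q)$ and $p'=M'\one$. The vector $s$ found above for $M'$ satisfies
\[
s^\top Ms+\tfrac14|p^\top s|\le-\tfrac{1-\delta}{16}\|p'\|_2^2+\tfrac54\delta.
\]
Since $(1-\delta)\|p'\|_2^2\ge\|p-q\|_2^2\ge\|p\|_2^2-2\delta$, the lemma follows.
\end{proof}

\subsection{Splitting Along a Subgraph}

The \emph{degree distribution} of a subgraph $F$ with $e$ edges is given by $\mu_v=\deg_F(v)/(2e)$, with $\mu_v=0$ outside $F$.

\begin{theorem}[Palette Splitting]\label{thm:split}
Let $0<\rho\le1$ be rational, and let $K\ge64/\rho$. Let $F$ be a subgraph of $G$ with $e\ge1$ edges, maximum degree $\Delta$, minimum degree at least $128\ln(256/\rho)$, and degree distribution $\mu$. Then we can detect solutions $\phi$ with $\cp_\phi(\mu)\ge\rho$ in time
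\[
O^*\big(2^{\min(K,|C|)}\cdot2^{\,n-\rho^2e/(2^{18}\Delta)}\big).
\]
\end{theorem}
\begin{proof}
Let $A$ be the adjacency matrix of $F$ divided by $2e$, padded with zeros so that it is indexed by $V$. Then $A\one=\mu$. For $y\in\{\pm1\}^V$ and $v\in V(F)$, let $f_v(y)$ be the average of $y$ over the neighbors of $v$ in $F$, so that $(Ay)_v=\mu_vf_v(y)$. Define
\[
\Phi(y)=y^\top Ay+\tfrac14\mu^\top y-4\sum_{v\in V(F)}\mu_v\max\big\{0,\,-f_v(y)-\tfrac18\big\}
\]
and $\cF=\{y:\Phi(y)\le-\rho/32\}$. The algorithm applies Lemma~\ref{lem:sides} to every split in $\Sigma_K$, with $\cF_+=\cF_-=\cF$.

\medskip\noindent\emph{The family is small.}
Let $y$ be uniformly random. The first two terms of $\Phi$ have mean zero. By Proposition~\ref{prop:mcd}, each $v\in V(F)$ satisfies
\[
\Pr[f_v(y)\le-1/8]\le\exp(-\deg_F(v)/128)\le\rho/256.
\]
Each maximum in the third term is at most one, so $\Ex\Phi\ge-\rho/64$.

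Flipping $y_u$ changes the first term by at most $4\mu_u$ and the second by $\mu_u/2$. For each neighbor $v$ of $u$ in $F$, it changes $\mu_vf_v(y)$ by $1/e$, so it changes the third term by at most $8\mu_u$. We may therefore take $\gamma_u=13\mu_u$ in Proposition~\ref{prop:mcd}. Since $\sum_u\mu_u^2\le\Delta/(2e)$, we get
\[
\frac{|\cF|}{2^n}\le\exp\Big(-\frac{2(\rho/64)^2\cdot2e}{169\Delta}\Big)\le2^{-\rho^2e/(2^{18}\Delta)}.
\]
This proves the time bound.

\medskip\noindent\emph{Passing to subsets.}
We claim that
\begin{equation}\label{eq:subsets}
\Phi(y)\le x^\top Ax+\tfrac14\mu^\top x\qquad\text{whenever }y\le x.
\end{equation}
Write $x=y+2\one_Z$, where $\one_Z$ is the $0/1$ indicator vector of a set $Z$. Expanding,
\[
x^\top Ax+\tfrac14\mu^\top x=y^\top Ay+\tfrac14\mu^\top y+4\sum_{v\in Z\cap V(F)}\mu_v\big(f_v(y)+\tfrac18\big)+4\,\one_Z^\top A\one_Z.
\]
The last term is nonnegative, and the term before it is at least the third term of $\Phi(y)$. This proves \eqref{eq:subsets}.

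\medskip\noindent\emph{Some split succeeds.}
Let $\phi$ be a solution with $\cp_\phi(\mu)\ge\rho$. Every edge of $F$ joins two different colors. So there is a map $h\in\cH(C,K)$ under which the two colors collide for at most a $1/K$ fraction of these edges.

Let $M_{ij}$ be the sum of $A_{uv}$ over all $u,v$ with $h(\phi(u))=i$ and $h(\phi(v))=j$. Then $\tr M\le1/K\le\rho/64$. The entries of $p=M\one$ are sums of the weights $\mu(\phi^{-1}(c))$ over disjoint sets of colors, so $\|p\|_2^2\ge\cp_\phi(\mu)\ge\rho$.

Take $s$ from Lemma~\ref{lem:cut}, and put $\sigma=s\circ h$ and $x=\sigma\circ\phi$. Then
\[
x^\top Ax+\tfrac14|\mu^\top x|=s^\top Ms+\tfrac14|p^\top s|\le-\frac\rho{16}+\frac\rho{32}=-\frac\rho{32}.
\]
Applying \eqref{eq:subsets} to $x$ and to $-x$ shows that all subsets of both sides lie in $\cF$. Hence the algorithm answers YES on the split $\sigma$.
\end{proof}

\subsection{Splitting Along Short Lists}

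Theorem~\ref{thm:split} is strongest when the collision probability is large. The next lemma covers the opposite situation, provided that the lists are short.

\begin{lemma}[Short Lists]\label{lem:short}
Let $W$ be a nonempty set of vertices whose lists have size at most $\ell$, and let $K\ge8\ell^2$. Then we can detect solutions $\phi$ with $\cp_\phi(W)\le1/(8\ell^2)$ in time
\[
O^*\big(2^{\min(K,|C|)}\cdot2^{\,n-|W|/(32\ell^2)}\big).
\]
\end{lemma}
\begin{proof}
For a split $\sigma$ and $v\in W$, let $g_v=\sum_{c\in L_v}\sigma(c)$. Define
\[
\cF_\pm=\Big\{y:\sum_{v\in W}(\ell\mp g_v)\,y_v\le-|W|/2\Big\}.
\]
The coefficients $\ell\mp g_v$ lie in $[0,2\ell]$. So both families are closed under taking subsets, and by Proposition~\ref{prop:mcd} each has size at most $2^{n-|W|/(32\ell^2)}$. We apply Lemma~\ref{lem:sides} with these families to every $\sigma\in\Sigma_K$.

Let $\phi$ be a solution as in the statement. Choose $h\in\cH(C,K)$ and $s\in\{\pm1\}^K$ uniformly at random, and put $\sigma=s\circ h$ and $x=\sigma\circ\phi$. For all colors $c,c'$ we have $\Ex[\sigma(c)\sigma(c')]=\Pr[h(c)=h(c')]\ge0$. As $\phi(v)\in L_v$, this gives $\Ex[g_vx_v]\ge1$. It also gives
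\[
\Ex\Big(\sum_{v\in W}x_v\Big)^2\le|W|^2\big(\cp_\phi(W)+1/K\big)\le\frac{|W|^2}{4\ell^2}.
\]
By Cauchy--Schwarz, $\Ex\big|\sum_{v\in W}x_v\big|\le|W|/(2\ell)$. So some $\sigma\in\Sigma_K$ satisfies
\[
\ell\,\Big|\sum_{v\in W}x_v\Big|-\sum_{v\in W}g_vx_v\le-|W|/2.
\]
For this split, $x\in\cF_+$ and $-x\in\cF_-$, and the algorithm answers YES.
\end{proof}

\section{Coloring Algorithm Template}\label{sec:template}

Throughout this section, $k\ge2$ is an upper bound on the list sizes. Let $b=2^{32}$, and let $d$ be the least power of two such that
\begin{equation}\label{eq:d}
d\ge b\qquad\text{and}\qquad\sqrt d\ge512\ln(256kd^4).
\end{equation}
Put $R=4^bd$ and $\Lambda=R^{b+2}$. Then $\log k\le d=O(\log^2k)$ and $\Lambda=O(\log^{2b+4}k)$. We will also use the fact that
\begin{equation}\label{eq:D}
\sqrt D\ge512\ln(256D^4)\qquad\text{for all }D\ge b.
\end{equation}

Our goal is the following result.

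\begin{theorem}[Template]\label{thm:template}
Let $\tau$ be a rational number with $1/(kd^4)\le\tau\le1/d^4$, and let $K=\lceil64/\tau\rceil$. There is a deterministic algorithm running in time
\[
O^*\big(2^{\min(K,|C|)}\cdot2^{\,n-\tau^2n/(2^{19}\Lambda)}\big)
\]
that either decides the instance, or returns a nonempty set $U\subseteq V$ such that every solution $\phi$ has $\cp_\phi(U)\le256d\tau$.
\end{theorem}

If $n<\Lambda$, the basic algorithm meets this bound. We assume $n\ge\Lambda$ from now on.

\subsection{Separating the Hubs}

An \emph{arc} is an ordered pair of adjacent vertices. Greedily choose a maximal set of arcs in which every vertex has out-degree at most $d$ and in-degree at most $\Lambda$. Both orientations of an edge may be chosen. Write $\out(v)$ for the out-degree of $v$, and let $H$ be the set of vertices with in-degree exactly $\Lambda$. We call these vertices \emph{hubs}.

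There are at most $dn$ arcs, so
\begin{equation}\label{eq:hubs}
|H|\le dn/\Lambda\qquad\text{and}\qquad k^{|H|}\le2^{d^2n/\Lambda}.
\end{equation}
By maximality, a vertex with out-degree below $d$ sends an arc to each of its neighbors outside $H$. That is,
\begin{equation}\label{eq:deg}
\text{if }\out(v)<d\text{, then }|N(v)\setminus H|\le\out(v).
\end{equation}

\subsection{Constant Degrees}

We first handle the case where many vertices have out-degree below $b$. The next lemma adapts the domination argument of \cite{BHKK} to lists.

\begin{lemma}[Disjoint Neighborhoods]\label{lem:dom}
Suppose an instance has at most $n$ vertices, and we are given $r\le n/(4b)$ vertices whose closed neighborhoods are pairwise disjoint and have size at most $b$. Then the instance can be decided in $O^*(2^{n-r/2^b})$ time.
\end{lemma}
\begin{proof}
If some list is empty, answer NO. Otherwise let $m_c(Y)$ count the maximal independent sets of $G[V_c]$ that are contained in $Y$. The sum
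\[
\sum_{Y\subseteq V}(-1)^{|V\setminus Y|}\prod_{c\in C}m_c(Y)
\]
counts the ways to cover $V$ with one such set per color. It is positive exactly when there is a solution.

If $c\in L_v$, then every maximal independent set of $G[V_c]$ meets $N[v]$. So a term vanishes unless $Y$ meets all $r$ given neighborhoods. Let $B$ be their union. At most $2^{|B|}(1-2^{-b})^r$ choices of $Y\cap B$ remain.

Fix one choice $Y_0$. A graph with at most $n$ vertices has at most $3^{n/3}$ maximal independent sets \cite{MM}, and they can be listed with polynomial delay \cite{Tsukiyama}. For each color, list these sets, keep those whose intersection with $B$ lies in $Y_0$, and tabulate their intersections with $V\setminus B$. One fast zeta transform then gives $m_c(Y_0\cup Y_1)$ for all $Y_1\subseteq V\setminus B$. Since $|B|\le n/4$, this takes $O^*(3^{n/3}+2^{n-|B|})=O^*(2^{n-|B|})$ time. Summing over $Y_0$ proves the bound.
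\end{proof}

\begin{lemma}[Constant Out-Degree]\label{lem:low}
If at least $n/2$ vertices have out-degree below $b$, then the instance can be decided in $O^*(2^{n-n/\Lambda})$ time.
\end{lemma}
\begin{proof}
Let $U_0$ be the set of vertices outside $H$ with out-degree below $b$. By \eqref{eq:hubs}, $|U_0|\ge n/4$. By \eqref{eq:deg}, the set $N_v=N[v]\setminus H$ has size at most $b$ for each $v\in U_0$. Define the \emph{load} of a vertex to be the number of sets $N_v$, with $v\in U_0$, that contain it. The loads sum to at most $bn$.

For each $v\in U_0$, one of the $b+1$ intervals $[R^j,R^{j+1})$ with $0\le j\le b$ contains the load of no vertex in $N_v$. So a single $j$ works for all $v$ in some set $U_1\subseteq U_0$ of size at least $n/(8b)$. Let $H'$ be the set of vertices with load at least $R^{j+1}$. Then
\[
|H'|\le bn/R^{j+1}\le n/(16b).
\]

There are at least $n/(16b)$ vertices $v\in U_1\setminus H'$. For each of them, all vertices of $N_v\setminus H'$ have load below $R^j$. So each such set meets at most $bR^j$ of the sets, counting itself. Greedily choose $r=\lceil n/(16b^2R^j)\rceil$ of them that are pairwise disjoint. These are closed neighborhoods in $G-H-H'$, and $r\le n/(4b)$ because $n\ge\Lambda$.

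Guess the colors of $H\cup H'$, and apply Lemma~\ref{lem:dom} to each residual instance. Each call takes $O^*(2^{n-\gamma})$ time, where $\gamma=n/(2^{b+4}b^2R^j)$. The logarithm of the number of guesses is at most
\[
d|H|+d|H'|\le\frac n{16^bR^j}+\frac{bn}{4^bR^j}\le\frac\gamma2.
\]
Finally, $\gamma/2\ge n/R^{b+1}\ge n/\Lambda$.
\end{proof}

\subsection{Larger Degrees}

\begin{lemma}[Finding a Subgraph]\label{lem:subgraph}
Suppose fewer than $n/2$ vertices have out-degree below $b$. In polynomial time we can find a power of two $D$ with $b\le D\le d$, a subgraph $F$ with degree distribution $\mu$, and a set $U\subseteq V$ such that
\begin{enumerate}
\item $F$ has at least $n$ edges, minimum degree at least $\sqrt D/4$, and maximum degree at most $2\Lambda$,
\item $|U|\ge n/(8\sqrt D)$, and every $v\in U$ has $\out(v)<2D$, and
\item $\cp_\phi(U)\le256D\cdot\cp_\phi(\mu)$ for every solution $\phi$.
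\end{enumerate}
\end{lemma}
\begin{proof}
The sum of $D^{-1/2}$ over powers of two $D\ge b$ is less than $1/2$. So for some such $D\le d$, the set $U_D=\{v:D\le\out(v)<2D\}$ has size at least $n/\sqrt D$.

The arcs leaving vertices of $U_D$ cover at least $n\sqrt D/2$ distinct edges. Start with the graph formed by these edges, and repeatedly delete a vertex of degree below $\sqrt D/4$. The resulting graph $F$ has $e\ge n\sqrt D/4\ge n$ edges. Its maximum degree is at most $d+\Lambda\le2\Lambda$. This proves the first item.

Let $U=U_D\cap V(F)$. Each edge of $F$ comes from an arc with its tail in $U$, so $e\le2D|U|$. This proves the second item. It also shows that every $v\in U$ has
\[
\mu_v\ge\frac{\sqrt D/4}{2e}\ge\frac1{16\sqrt D\,|U|},
\]
and the third item follows from \eqref{eq:cp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:template}]
If Lemma~\ref{lem:low} applies, we are done. Otherwise take $D$, $F$, $\mu$, and $U$ from Lemma~\ref{lem:subgraph}. Set
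\[
\rho=\begin{cases}\tau&\text{if }D=d,\\ D^{-4}&\text{if }D<d.\end{cases}
\]
In both cases $\rho\ge\tau$, so $K\ge64/\rho$. By \eqref{eq:d} in the first case and \eqref{eq:D} in the second, $F$ has minimum degree at least $128\ln(256/\rho)$. Run the algorithm of Theorem~\ref{thm:split}. Since $e/\Delta\ge n/(2\Lambda)$, it stays within the time bound.

If it answers YES, we are done. Otherwise every solution $\phi$ has $\cp_\phi(\mu)<\rho$, and hence
\begin{equation}\label{eq:spread}
\cp_\phi(U)\le256D\rho.
\end{equation}
If $D=d$, we return $U$.

Suppose instead that $D<d$, and put $\ell=2D\le d$. By \eqref{eq:deg}, each vertex of $U$ has fewer than $\ell$ neighbors outside $H$. Guess the colors of $H$. In each residual instance, delete the vertices of $U\setminus H$ whose lists still have at least $\ell$ colors. This preserves the answer. Let $W$ be the set of vertices of $U$ that remain.

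If $|W|\le|U|/2$, at most $n-|U|/2$ vertices remain, and we run the basic algorithm. If $|W|>|U|/2$, we apply Lemma~\ref{lem:short} to $W$, which is allowed because $K\ge64d^4\ge8\ell^2$. We answer YES if any of these calls does, and NO otherwise.

To see that this is correct, let $\phi$ be a solution, and consider the guess that agrees with $\phi$ on $H$. The restriction of $\phi$ solves the instance obtained from this guess. If $|W|\le|U|/2$, the basic algorithm answers YES. Otherwise \eqref{eq:cp} and \eqref{eq:spread} give
\[
\cp_\phi(W)\le4\cp_\phi(U)\le\frac{1024}{D^3}\le\frac1{8\ell^2},
\]
so the algorithm of Lemma~\ref{lem:short} answers YES.

In either case, the call saves at least
\[
\frac{|U|}{64\ell^2}\ge\frac n{2^{11}D^{5/2}}\ge\frac n{d^3}
\]
in the exponent. By \eqref{eq:hubs}, the net saving over all guesses is at least $n/d^3-d^2n/\Lambda\ge n/\Lambda$. So this case also meets the time bound.
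\end{proof}

\section{Vertex Coloring Algorithm}\label{sec:vertex}

\subsection{Few Colors}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
Apply Theorem~\ref{thm:template} with $\tau=1/(kd^4)$. Suppose it returns a set $U$. Every solution would then satisfy
\[
1/k\le\cp_\phi(U)\le256/(kd^3),
\]
which is impossible, so we answer NO. The runtime is $O^*(2^{k+(1-\eps_k)n})$ for $\eps_k=1/(2^{19}k^2d^8\Lambda)$. Since $d^8\Lambda$ is polylogarithmic in $k$, the theorem follows.
\end{proof}

\subsection{Many Colors}

When the palette is large, the template may return a set on which all solutions are spread out. We use this set to find many vertices with distinct colors.

\begin{lemma}[Finding Distinct Colors]\label{lem:rainbow}
Suppose that for every $Z\subseteq V$ we can detect solutions that are injective on $Z$ in $O^*(2^{n-|Z|})$ time. Then, given a nonempty set $U\subseteq V$ and a rational $\kappa>0$, we can detect solutions $\phi$ with $\cp_\phi(U)\le\kappa$ in $O^*(1+2^{n-1/(225\kappa)})$ time.
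\end{lemma}
\begin{proof}
We always have $\cp_\phi(U)\ge1/|U|$, so we may assume $\kappa|U|\ge1$. Let $J=\lceil100\kappa|U|\rceil\le101\kappa|U|$. Each map in $\cH(U,J)$ partitions $U$ into $J$ buckets.

For every such map, and every bucket $B$ of size at least $1/(202\kappa)$, we run the assumed algorithm on all $Z\subseteq B$ with $|B\setminus Z|\le|B|/100$. There are at most $2^{0.09|B|}$ such sets. So each bucket takes $O^*(2^{n-0.9|B|})$ time, which is within the bound.

Let $\phi$ be a solution with $\cp_\phi(U)\le\kappa$. Write $\pi(B)$ for the number of unordered pairs of distinct vertices in $B$ with the same color. Then $\pi(U)\le\kappa|U|^2/2$. For a uniformly random map in $\cH(U,J)$,
\[
\Ex\sum_B\big(|B|-100\,\pi(B)\big)\ge|U|-\frac{50\kappa|U|^2}J\ge\frac{|U|}2.
\]
Hence some bucket of some map has $|B|-100\,\pi(B)\ge|U|/(2J)\ge1/(202\kappa)$. Removing one vertex from each of its $\pi(B)\le|B|/100$ pairs leaves a set $Z$ on which $\phi$ is injective. This set is among those we try.
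\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is sufficiently large. It suffices to decide, for each $q\le n$, the instance in which every list is $[q]$.

Apply Theorem~\ref{thm:template} with $k=n$ and $\tau=\Lambda/\lceil n^{1/3}\rceil$. This value lies in the allowed range, because $d$ and $\Lambda$ are polylogarithmic in $n$. We have
\[
K\le n^{1/3}\qquad\text{and}\qquad\frac{\tau^2n}{2^{19}\Lambda}\ge\frac{\Lambda n^{1/3}}{2^{21}}\ge2n^{1/3},
\]
so the template runs in $O^*(2^{n-n^{1/3}})$ time.

If the template decides the instance, we are done. Otherwise it returns a set $U$ with $\cp_\phi(U)\le\kappa$ for every solution $\phi$, where $\kappa=256d\tau$. To finish with Lemma~\ref{lem:rainbow}, we must detect solutions that are injective on a given set $Z$.

No such solution exists if $|Z|>q$. Otherwise, since all lists are equal, we may rename colors so that the vertices of $Z$ receive $1,\dots,|Z|$ in a fixed order. We fix these colors and run the basic algorithm on the residual instance, which has $n-|Z|$ vertices.

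Lemma~\ref{lem:rainbow} now decides the instance in $O^*(2^{n-1/(225\kappa)})$ time. Since $1/\kappa=\Omega(n^{1/3}/(d\Lambda))$, this is the claimed bound. The saving is superpolynomial, so it absorbs the factors hidden by $O^*$.
\end{proof}

\section{List Coloring Algorithm}\label{sec:list}

The proof of Theorem~\ref{thm:main} used equal lists only to rename colors. With arbitrary lists, we let a determinant choose the colors of $Z$.

\begin{lemma}[Distinct Colors by Determinants]\label{lem:det}
Given $Z\subseteq V$, we can detect solutions that are injective on $Z$ in $O^*(2^{n-|Z|})$ time with a randomized algorithm. The algorithm never answers YES incorrectly, and it misses such a solution with probability at most $2^{-n}$.
\end{lemma}
\begin{proof}
Assume $|Z|\le|C|$, since otherwise no such solution exists. We work over a field of characteristic two. Introduce a variable $w_{v,c}$ for each $v\in V\setminus Z$ and $c\in C$. For $Y\subseteq V\setminus Z$, let
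\[
a_c(Y)=\sum_I\prod_{v\in I}w_{v,c},
\]
where $I$ ranges over the independent subsets of $Y\cap V_c$.

Define a square matrix $B(Y)$ with one column per color. It has one row per vertex of $Z$, and $|C|-|Z|$ dummy rows. Using a new variable $u_{i,c}$ for each entry, set
\[
B(Y)[i,c]=\begin{cases}
u_{i,c}\,a_c(Y\setminus N(i))&\text{if }i\in Z\text{ and }c\in L_i,\\
0&\text{if }i\in Z\text{ and }c\notin L_i,\\
u_{i,c}\,a_c(Y)&\text{if $i$ is a dummy row.}
\end{cases}
\]
Let $P=\sum_{Y\subseteq V\setminus Z}\det B(Y)$.

A term in the expansion of $\det B(Y)$ consists of a bijection $\psi$ from rows to colors and an independent set $I_c\subseteq Y\cap V_c$ for each color $c$. These must satisfy $\psi(z)\in L_z$ and $I_{\psi(z)}\cap N(z)=\emptyset$ for all $z\in Z$. The monomial of a term determines $\psi$ and all the sets $I_c$, so different terms have different monomials.

A term appears once for each $Y\supseteq\bigcup_cI_c$. In characteristic two, it therefore survives in $P$ exactly when $\bigcup_cI_c=V\setminus Z$. A surviving term yields a solution that is injective on $Z$: give each $z\in Z$ the color $\psi(z)$, and give every other vertex $v$ any color $c$ with $v\in I_c$. Conversely, every such solution yields a surviving term. Hence $P\ne0$ exactly when such a solution exists.

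The degree of $P$ is at most $(n+1)|C|$. Choose a field with between $2^n(n+1)|C|$ and twice that many elements, evaluate $P$ at a uniformly random point, and answer YES if the value is nonzero. By the Schwartz--Zippel lemma \cite[Theorem 7.2]{MR}, a nonzero $P$ vanishes at this point with probability at most $2^{-n}$.

The values $a_c(Y)$ satisfy \eqref{eq:rec} with an extra factor $w_{v,c}$ in the second term. We can thus compute all of them, and then all of the determinants, in $O^*(2^{n-|Z|})$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
All lists have size at most $n$, so we can apply Theorem~\ref{thm:template} with the same $k$ and $\tau$ as in the proof of Theorem~\ref{thm:main}. If it returns a set $U$, we apply Lemma~\ref{lem:rainbow} with $\kappa=256d\tau$, using Lemma~\ref{lem:det} as the subroutine. The runtime analysis is unchanged.

No subroutine answers YES on an instance without a solution. If a solution exists and the template does not decide the instance, then that solution is injective on one of the sets $Z$ that we try. The call for this set succeeds with probability at least $1-2^{-n}$.
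\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that \VC{} and \LC{} can be solved in $2^{n-n^{1/3-o(1)}}$ time on all graphs. For a coloring spread over about $k$ colors, the algorithm has two sources of savings:
\begin{description}
\item[Few colors] Palette splitting saves about $n/k^2$ in the exponent.
\item[Many colors] A set of vertices with distinct colors saves about $k$.
\end{description}
The two balance at $k\approx n^{1/3}$.

Akmal and Koana \cite{AK} achieve $\eps_k=\Omega(1/k)$ on line graphs. Does the same saving hold on all graphs? Proving this within our template would improve the saving in Theorem~\ref{thm:main} to about $\sqrt n$. Our proof uses a subgraph of only polylogarithmic degree, whereas in a hard instance without lists every vertex has degree at least $k$. Exploiting these additional edges seems to require a better treatment of hubs.

Two larger questions are untouched by our methods. Can \VC{} be solved in $(2-\eps)^n$ time for some constant $\eps>0$? Can it be solved in $O^*(2^n)$ time and polynomial space?

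\appendix

\section{Additional Related Work}\label{sec:related}

\paragraph*{Covering and Packing}
Recent sparsification theorems transfer the announced satisfiability bounds to \textsc{Set Cover} and \textsc{Set Packing} with sets of bounded size \cite{CMZ,KKN,Packing}. \textsc{List Edge Coloring} asks for $m$ disjoint triples of the form $\{uv,(u,c),(v,c)\}$, so under those bounds the packing result of \cite{Packing} solves it in $2^{o(m)}$ time. In \VC{} the color classes can have any size, and these theorems do not apply.

\paragraph*{Other Problems at the $2^n$ Barrier}
Subexponential savings over $2^n$ are known for computing the permanent and counting Hamiltonian cycles \cite{Bjorklund16,Li}. Those algorithms use algebraic self-reductions and precomputed tables, and are unrelated to palette splitting. For \VC, a runtime of $(2-\eps)^n$ is known to follow from the asymptotic rank conjecture \cite{BCHKP}.

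\paragraph*{Guessing Colors to Shorten Lists}
Zamir \cite{Zamir21} distinguishes graphs with many low degree vertices from graphs in which guessing a few colors shortens most lists. Section~\ref{sec:template} follows the same broad plan. The difference is that palette splitting needs only polylogarithmic degree and the domination argument is used only at an absolute constant degree. This is why our losses are polynomial in $k$.

\end{document}
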